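\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Construction}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Int}{Int}

\title[An h-Principle with Index Bounds]{An h-Principle for Functions with Prescribed Index Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a compact cobordism of dimension $d$ and let $4\le a<b\le d-4$. We consider the space of functions on $W$ whose Hessian at every critical point has at least $a$ negative and at least $d-b$ positive eigenvalues. We prove that whenever this space is non-empty, it is weakly equivalent to the corresponding space of formal solutions. Thus handles can be traded in families with any number of parameters, subject only to a bundle-theoretic obstruction. The case $b=a+1$ is a two-index theorem with no stable range.
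\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first describe the spaces to be studied. Let $W:M_0\rightsquigarrow M_1$ be a compact smooth cobordism of dimension $d$. The $M_i$ may have boundary, in which case $W$ has side boundary $\partial M_0\times[0,1]$. Fix a Riemannian metric and a smooth function $f_0:W\to[0,1]$ with $f_0^{-1}(i)=M_i$, which has no critical points near $\partial W$ and is the projection on the side boundary.

\begin{defn}
Let $X=X^{[a,b]}$ be the set of symmetric bilinear forms on a $d$-dimensional vector space having at least $a$ negative and at least $d-b$ positive eigenvalues.
\begin{enumerate}
\item[(i)] The space $\F^{[a,b]}(W)$ consists of the smooth functions $f:W\to[0,1]$ with $f^{-1}(i)=M_i$, equal to $f_0$ near $\partial W$, whose Hessian at every critical point lies in $X$.
\item[(ii)] The space $h\F^{[a,b]}(W)$ consists of the pairs $(\alpha,Q)$ of a $1$-form and a symmetric $2$-tensor, equal to $(df_0,\nabla^2f_0)$ near $\partial W$, such that $Q\in X$ at every zero of $\alpha$.
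\end{enumerate}
We use the $C^\infty$ topology. Compact families are understood to be standard on a common neighborhood of $\partial W$.
\end{defn}

A Morse function lies in $\F^{[a,b]}(W)$ exactly when all of its indices lie in $[a,b]$. Births and deaths among these indices are also permitted, as are more degenerate critical points subject to the stated bounds.

\begin{thmA}
Let $4\le a<b\le d-4$. Suppose that $(W,M_0)$ is $(a-1)$-connected and that $(W,M_1)$ is $(d-b-1)$-connected. Then the map
$$j:\F^{[a,b]}(W)\longrightarrow h\F^{[a,b]}(W),\qquad f\mapsto(df,\nabla^2f),$$
is a weak homotopy equivalence.
\end{thmA}

The two connectivity hypotheses are necessary for the source to be non-empty. The statement fails for $a=b$, as a non-trivial $h$-cobordism shows.

The existence of a single function with the given indices is the handle trading theorem of Smale and Wall \cite{W}. For families, the best result we know of is the parametrized handle exchange theorem of Hatcher \cite{H} and Igusa \cite[p.~211]{I88}; see also \cite[\S2.3]{F}. It concerns generalized Morse functions with indices in $[i,j]$. It removes the index $i$ from a $k$-parameter family if $(W,M_0)$ is $i$-connected, $j\ge i+2$, and
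$$i\le d-k-4,\qquad i\le d-k-2-\min(j-1,k-1).$$
The number of parameters is therefore always less than $d$. The resulting two-index theorem is a principal step in Igusa's stability theorem for pseudoisotopies, and it is used in the study of positive scalar curvature \cite{Wa,F}.

Without index bounds there are the $h$-principles of Igusa \cite{I84}, Vassiliev \cite{V} and Eliashberg--Mishachev \cite{EM00,EM12}; see also \cite{K}. These cannot be expected to control indices, because an index bound constrains the global topology of $W$. Madsen and Weiss \cite{MW} use Vassiliev's theorem in their work on the Mumford conjecture. Perlmutter \cite{P} points out that no counterpart is available once the indices are bounded, and computes the classifying spaces of his index-bounded cobordism categories by other means. For bordism groups of index-bounded functions see also \cite{Wr}. Theorem A is an $h$-principle with index bounds on each individual cobordism, before any passage to bordism classes or classifying spaces.

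\begin{corB}
Let $W,a,b$ be as in Theorem A. Let $E\to S$ be a smooth bundle over a compact manifold with fibre $W$, whose structure group preserves $f_0$ near $\partial W$.
\begin{enumerate}
\item[(i)] There is a function on $E$ lying in $\F^{[a,b]}$ on each fibre if and only if there is a fibrewise formal solution. This holds whatever the dimension of $S$.
\item[(ii)] The space $\F^{[a,b]}(W)$ is $\bigl(\binom{b-a+3}{2}-3\bigr)$-connected. Hence such a function exists whenever $\dim S\le\binom{b-a+3}{2}-2$.
\item[(iii)] Suppose $W$ is an $h$-cobordism and $E$ has a nowhere vanishing fibrewise $1$-form equal to $df_0$ near the boundary. Then for every $4\le a\le d-5$ there is a function on $E$ lying in $\F^{[a,a+1]}$ on each fibre.
\end{enumerate}
\end{corB}

\begin{remark}
We do not treat bounds with $a\le3$ or $b\ge d-3$. We also do not claim that the functions produced have only birth--death singularities. For $b=a+1$ their Hessians have corank at most one.
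\end{remark}

\subsection{Outline of the proof of Theorem A}
A local argument, based on holonomic approximation and wrinkling, turns a formal solution into a function with critical points of all indices. Each unwanted critical point comes with a \emph{marking}, which records the formal data. We then remove these points one index at a time.

Suppose that a critical point has only $q$ positive directions. By the connectivity hypothesis its ascending $q$-disk can be swept away across a $(q+1)$-disk. If the function is standard on this disk we call it a \emph{channel}. A ridge raised along a channel removes the critical point.

In a family the channels must be chosen locally, and the choices cannot be made to agree. As in the parametrized surgery of \cite[\S6]{MW}, \cite[\S6]{GRW} and \cite[\S4]{P}, we make many disjoint choices and use all of them at once. Two new difficulties arise. First, many ridges meet at one possibly degenerate critical point; we combine them by a regularized maximum, a device borrowed from pluripotential theory. Second, the disks may have dimension far above $d/2$, so general position does not separate them. They do, however, meet the descending manifolds only in curves. We separate these curves and push everything else upward, one range of levels at a time.

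\subsection{Organization}
Section \ref{s:marked} reduces Theorem A to a local statement and a trading theorem. The local statement is proven in Section \ref{s:local}. Section \ref{s:channels} deduces the trading theorem from the existence of channels, which are constructed in Sections \ref{s:low}--\ref{s:high}.

\section{Marked Families}\label{s:marked}

Fix $W,a,b$ as in Theorem A; note that $d\ge9$. Let $T=D^k$. Differentials and Hessians of functions on $T\times W$ are taken along $W$, and $\Sigma(f)\subset T\times W$ is the set of critical points. Vector fields on $W$ are tangent to the side boundary.

A \emph{formal family} is a smooth $T$-family $(\alpha,Q)$ in $h\F^{[a,b]}(W)$ which near $\partial T$ is the image under $j$ of a given family of functions. Homotopies are constant near $\partial T$. We must show that every formal family is homotopic to one in the image of $j$.

For an $a$-plane $\xi$, let $X_\xi\subset X$ consist of the forms that are negative definite on $\xi$. Such a form is determined by its restriction to $\xi$, the orthogonal complement of $\xi$, and a form on the quotient by $\xi$ with at least $d-b$ positive eigenvalues. The last of these sets is star-shaped about any positive definite form, so $X_\xi$ is contractible. Dually, for a $(d-b)$-plane $\eta$, the set $X^\eta$ of forms in $X$ that are positive definite on $\eta$ is contractible.

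\begin{defn}
Let $f$ be a smooth $T$-family of functions $W\to[0,1]$, with the boundary behavior required in $\F^{[a,b]}(W)$. A \emph{marking} of $f$ consists of a tensor $Q$ such that $(df,Q)$ is a formal family, together with a cover of $\Sigma(f)$ by relatively open sets $\Sigma_0,\Sigma_+,\Sigma_-$ with $\Sigma_+\cap\Sigma_-=\emptyset$, and the following data and conditions:
\begin{enumerate}
\item[(i)] on $\Sigma_0$ we have $Q=\Hess f$, and $\Sigma_0$ contains the critical points near $\partial T$;
\item[(ii)] over $\Sigma_+$ there is a rank $a$ subbundle $\xi\subset TW$ on which both $Q$ and $\Hess f$ are negative definite;
\item[(iii)] over $\Sigma_-$ there is a rank $d-b$ subbundle $\eta\subset TW$ on which both $Q$ and $\Hess f$ are positive definite.
\end{enumerate}
Marked families are \emph{equivalent} if their formal families $(df,Q)$ are homotopic.
\end{defn}

A marking persists under a $C^2$-small perturbation of $f$: shrink the cover, extend the bundles to neighborhoods, and adjust $Q$ slightly. We will also use the following two observations.

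\begin{remark}\label{r:formal}
Altering $Q$ away from the zeros of $\alpha$ does not change the homotopy class of $(\alpha,Q)$. Neither does altering $\alpha$ inside a set on which $Q$ takes values in $X$. In both cases the linear homotopy works.
\end{remark}

\begin{proposition}\label{p:local}
Every formal family is homotopic to that of a marked family.
\end{proposition}

\begin{theorem}\label{t:trade}
Let $0\le q<d-b$, and let $f$ be a marked family all of whose critical points have at least $q$ positive eigenvalues. Suppose that one of the following holds:
\begin{enumerate}
\item[(I)] $q\le3$;
\item[(II)] every critical point has at least $m$ negative eigenvalues, where $4\le m\le a$.
\end{enumerate}
Then $f$ is equivalent to a marked family all of whose critical points have at least $q+1$ positive eigenvalues. In case (II) the new family also satisfies (II), with the same $m$.
\end{theorem}

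\begin{proof}[Proof of Theorem A, assuming these two results]
Start with a marked family $f$. Passing to $1-f$ reverses the cobordism, replaces $[a,b]$ by $[d-b,d-a]$, and exchanges $\Sigma_+$ with $\Sigma_-$. It preserves our hypotheses.

Apply case (I) to $1-f$ for $q=0,1,2,3$. Every critical point of $f$ now has at least four negative eigenvalues. Next apply case (II) to $f$, with $m=4$, for $q=0,\dots,d-b-1$. Finally apply case (II) to $1-f$, with $m=d-b$, for $q=4,\dots,a-1$. The resulting family lies in $\F^{[a,b]}(W)$.

Over $\Sigma_+$ both $Q$ and $\Hess f$ are now sections of a bundle with contractible fibres $X_\xi$, and they agree outside a compact subset. They are thus homotopic by a compactly supported homotopy. The same holds over $\Sigma_-$. Extending these homotopies to tensors on $T\times W$ and using Remark \ref{r:formal}, we get $(df,Q)\simeq j(f)$.
\end{proof}

\begin{proof}[Proof of Corollary B]
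The map $j$ induces a fibrewise weak equivalence of bundles over $S$, hence a weak equivalence of their section spaces. Sections may be smoothed because the conditions are open. This gives (i), and (iii) is a special case.

For (ii), order the eigenvalues increasingly. Adding multiples of the identity shows that $X\simeq\{\lambda_a<\lambda_{b+1}\}$. This is the complement of a stratified set of codimension $\kappa=\binom{b-a+3}{2}-1$, so $X$ is $(\kappa-2)$-connected. The allowed values of $(\alpha,Q)$ at a point form the union $\{\alpha\ne0\}\cup\{Q\in X\}$, which has the homotopy type of the join $S^{d-1}*X$. The join is $(d+\kappa-2)$-connected, so $h\F^{[a,b]}(W)$ is $(\kappa-2)$-connected.
\end{proof}

\section{Constructing Marked Families}\label{s:local}

We use two theorems of Eliashberg and Mishachev.

\smallskip
\noindent\emph{Holonomic approximation} \cite[Chapter 3]{EM02}. Let $K$ be a compact polyhedron of positive codimension in a manifold. Let $s$ be a section of the bundle of $r$-jets of functions, holonomic near a subpolyhedron $K_0$. There is an arbitrarily $C^0$-small diffeomorphism $h$, isotopic to the identity and fixed near $K_0$, and a function near $h(K)$ whose $r$-jet is arbitrarily close to $s$ and equals $s$ near $K_0$.

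We apply this in total spaces over $T$, choosing the formal derivatives in the $T$-directions arbitrarily.

\smallskip
\noindent\emph{Fibred wrinkling} \cite[\S1.5]{EM97}. Let $F$ be a function on a manifold fibred over $T$. Let $\alpha$ be a nowhere zero fibrewise $1$-form, equal to $dF$ near a closed set whose complement is relatively compact. There is a function $f$, $C^0$-close to $F$ and equal to it near the closed set, whose critical points lie in finitely many disjoint balls. In each ball, in suitable fibred coordinates on source and target,
$$f=z^3+3(|t|^2-1)z-|x_-|^2+|x_+|^2.$$
The regularized differential of $f$ is a nowhere zero form equal to $df$ outside these balls. It is homotopic to $\alpha$ through nowhere zero forms, relative to the closed set.

\begin{proof}[Proof of Proposition \ref{p:local}]
All functions below are chosen with values in $(0,1)$ away from $M_0\cup M_1$.

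\emph{Step 1.} Triangulate $T\times W$ so finely that on each top simplex one of the following holds:
\begin{enumerate}
\item[(a)] $\alpha$ is nowhere zero;
\item[(b)] there are coordinates $(t,x,y)$ with $y\in\R^a$ such that $Q\in X_\xi$ throughout, where $\xi$ is spanned by the $y$-directions.
\end{enumerate}
Apply holonomic approximation along the codimension one skeleton, relative to the region near the boundary where the family is already holonomic. After moving the triangulation slightly and making a small homotopy, we have $(\alpha,Q)=(dF,\nabla^2F)$ near the skeleton, and (a) or (b) still holds on each cell.

\emph{Step 2.} Let $D$ be a cell of type (b). By Remark \ref{r:formal} we may change $\alpha$ freely away from $\partial D$. We claim that we can arrange $\alpha=dF$ near its zero set, with $\partial_y^2F<0$ at the zeros. This already holds in a collar of $\partial D$, and we work relative to a smaller collar.

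Write $\alpha=(\alpha_x,\alpha_y)$. After a small perturbation, which we make holonomically in the collar, $K=\{\alpha_x=0\}$ is a submanifold of codimension $d-a$ in the region under consideration. Choose a formal $2$-jet along $K$, holonomic in the collar, whose $y$-derivative is $\alpha_y$ and whose second $y$-derivative is negative definite near the zeros of $\alpha$. Holonomic approximation gives $h$ and a function $F'$ near $h(K)$. Replace $\alpha_x$ by $\alpha_x\circ h^{-1}$, and replace $\alpha_y$ by $\partial_yF'$ near $h(K)$. If the approximation is close, then $\partial_y^2F'<0$ at all zeros of the new $\alpha$.

Near these zeros, $N'=\{\partial_yF'=0\}$ is locally a graph over the variables $(t,x)$. We may thus regard $\alpha_x$ as a fibrewise $1$-form on $N'$. In the collar it is the differential of $F'|_{N'}$. Choose a hypersurface in $N'$ enclosing the zeros of $\alpha_x$, and apply holonomic approximation along it, inside $N'$. This gives a function $g$ near a displaced hypersurface with $dg$ close to $\alpha_x\neq0$. Extend $g$ over the enclosed region, agreeing with $F'$ in the collar. Near that region put
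$$F=F'+(g-F'|_{N'})\circ\mathrm{pr},$$
where $\mathrm{pr}$ is the projection to $N'$ along the $y$-directions. Then $\partial_yF=\partial_yF'$. Interpolate from $\partial_xF$ to $\alpha_x$ outside the enclosed region. This creates no zeros: off $N'$ we have $\alpha_y\ne0$, and near the hypersurface the two forms are close. The claim follows.

\emph{Step 3.} Now $\alpha=dF$ near all of its zeros. Put the zeros near the skeleton in $\Sigma_0$, and those in the open cells of type (b) in $\Sigma_+$. Extend $F$ to $T\times W$ and apply fibred wrinkling in the complement of the zero set.

Consider a wrinkle with $s$ variables $x_-$. If $s\ge a$, put it in $\Sigma_+$, with $\xi$ spanned by $a$ of these variables. Otherwise it has $d-s-1\ge d-b$ variables $x_+$, and we put it in $\Sigma_-$, with $\eta$ spanned by $d-b$ of them. Redefine $Q$ on its ball to take values in $X_\xi$ or $X^\eta$ respectively. By Remark \ref{r:formal}, neither this nor the passage from the regularized differential to $df$ changes the homotopy class.
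\end{proof}

\section{Channels}\label{s:channels}

For the rest of the paper we are in the situation of Theorem \ref{t:trade}. Put $n=d-q-1$, so that $n\ge b\ge5$.

\subsection{Setting up}
Delete $M_0$ and replace $f$ by $\log f$. Each $f_t$ is then a proper map to $(-\infty,0]$. Our modifications will have compact support in the interior and will keep the values there negative, so we can exponentiate at the end.

Let $Z\subset\Sigma(f)$ be the set of critical points with exactly $q$ positive eigenvalues. It is compact, lies over $\Int T$, and is contained in $\Sigma_+$. Non-isolated critical points have infinite codimension \cite{T}. After a small perturbation we may therefore assume that $f_t$ has finitely many critical points for all $t$ in a neighborhood of the projection of $Z$. All constructions take place over this neighborhood.

Apply the parametrized splitting lemma near $Z$, first along $\xi$ and then along the $q$ positive directions. We obtain a submanifold $B\supset Z$ of $T\times W$, submersive over $T$, and Euclidean bundles $E_-,E_+$ over $B$ of ranks $a,q$. A neighborhood of $B$ is identified with a neighborhood of the zero section of $E_-\oplus E_+$, and there
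\begin{equation}\label{e:model}
f=g(x)-|y_-|^2+|y_+|^2,\qquad x\in B.
\end{equation}
We call this neighborhood \emph{the chart}. We may assume that its critical points lie in $\Sigma_+$, and that $E_-=\xi$ at these points. Note that $\dim B_t=n+1-a\ge2$.

Let $N=\{y_+=0\}$. Choose a compact neighborhood $B_0$ of $Z$ in $B$, and a compact neighborhood $N_0$ of $B_0$ in $N$. Choose $\eps>0$ so that $f<-30\eps$ on $N_0$ and the chart contains the disks $|y_+|^2\le30\eps$ over a neighborhood of $N_0$. Put
$$R=\{x\in B_0,\ y_-=0,\ |y_+|^2\le20\eps\}.$$
The set $R_t$ has codimension $a\geq4$ in $W$.

\subsection{Channels}
Given $c\in\R$ and a function $\gamma:[0,1]\to(-\infty,c+9\eps)$ with $\gamma(1)>c+7\eps$, let
$$\Delta=\{(\sigma,y_+)\in[0,1]\times\R^q:\ \gamma(\sigma)+|y_+|^2\le c+9\eps\}.$$

\begin{defn}
A \emph{channel} of height $c$ for $f_t$ is an embedding of $\Delta\times D^n_\delta$ in $W$, for some $\gamma$ and some $\delta>0$, subject to the following conditions. The image of $\Delta\times0$ is called its \emph{core}.
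\begin{enumerate}
\item[(C1)] On the channel, $f_t=\gamma(\sigma)+|y_+|^2+z_1$, where $z\in D_\delta^n$.
\item[(C2)] Let $y_-$ denote the last $a$ coordinates of $z$, and put $x=(\sigma,z_1+|y_-|^2,z_2,\dots,z_{n-a})$. By (C1), $f_t$ has the form (\ref{e:model}) in these coordinates. Near $\sigma=0$ they must be coordinates on $B_t$ together with orthonormal fibre coordinates on $E_\pm$.
\item[(C3)] The core meets $R$ only in the $y_+$-disks over an initial interval of $\sigma$. This interval traces an arc $\beta\subset\Int B_0$ on which $|g-c|<\eps$.
\end{enumerate}
The channel \emph{serves} $(t,p)\in Z$ if $p$ can be joined to the initial point of $\beta$ by a path in $(\Int B_0)_t$ on which $|g-c|<\eps$.

A \emph{system of channels} is a finite set of smooth families of channels, over compact subsets of $\Int T$, with disjoint cores at each parameter. Every point of $Z$ must be served by a channel defined on a neighborhood of its parameter.
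\end{defn}

Only the core requires work, for the following reason.

\begin{lemma}\label{l:normal}
Let $\Delta\subset W$ be an embedded disk of codimension $n$ containing no critical point of $f_t$. Suppose that $h=f_t|_\Delta$ has finitely many critical points. Then $\Delta$ has tubular coordinates $(u,z)$ with $f_t=h(u)+z_1$. If $\Delta$ begins with the $y_+$-disks over an arc in $B_t$ on which $g$ is regular, these can be taken to satisfy (C2). Moreover, a channel for $f_t$ extends to a family of channels for nearby parameters.
\end{lemma}

\begin{proof}
At each critical point of $h$ choose a normal vector on which $df_t>0$. Near the initial arc choose such a vector tangent to $B_t$, which is possible since $\dim B_t\ge2$. Extend these choices to a nowhere zero section of the trivial normal bundle. Away from the critical points of $h$ we can add a tangent vector so as to make $df_t>0$ on it everywhere. Choose tubular coordinates in which this field is $\partial/\partial z_1$, and replace $z_1$ by $f_t-h$.

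For the last assertion, keep the initial part of the core fixed in the chart and use the Morse lemma with parameters in the variables $y_+$.
\end{proof}

\begin{proposition}\label{p:channels}
In case (II) there is a system of channels for $f$. In case (I) there is one after replacing $f$ by an equivalent marked family, which agrees with $f$ near $R$ and whose additional critical points have at least $q+1$ positive eigenvalues.
\end{proposition}

\subsection{Theorem \ref{t:trade} from Proposition \ref{p:channels}}
Fix a system of channels.

\begin{Construction}
Let $(t,p)\in Z$, and choose a channel of height $c$ serving it. The arcs $\beta$ of the channels at $t$ are disjoint, and they miss $p$. Since $\dim B_t\ge2$, we can reroute the serving path around them. We get an embedded arc, with $|g-c|<3\eps$, which meets these arcs only where it continues smoothly into the chosen one. Small variations of it do the same for the nearby points of $Z$.

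By compactness, all of $Z$ is taken care of by arcs in a compact subset $B_1\subset\Int B_0$ which meets the arcs $\beta$ only where (C2) applies. Let $\Omega$ be a thin open neighborhood of the cores and of the part of $R$ over $B_1$, taken inside the channels and the chart respectively. Then $\Omega$ is covered by coordinate systems of the form (\ref{e:model}), with transition maps orthogonal in $y_\pm$. In particular the bundle $E_-$ extends over $\Omega$.

Each $(t,p)\in Z$ now lies on an embedded arc in the $x$-space of $\Omega$. This arc starts just before $p$, runs into a channel, and stops when $g$ first reaches $c+7\eps$. Take tubular coordinates $(\sigma,z)$ around it in the $x$-space. Choose a function $u(\sigma)<c+6\eps$ with $u'>0$, such that $u<g$ at the start of the arc and $u>g$ at $p$. On
$$D=\{|z|\le\delta,\ |y_-|\le\delta,\ g+|y_+|^2\le c+8\eps\}\subset\Omega$$
consider the \emph{ridge}
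$$v=u(\sigma)-\Lambda|z|^2-\Lambda|y_-|^2+\kappa|y_+|^2.$$
Choose $\delta$ small, then $\kappa\in(0,1)$ with $\kappa|y_+|^2<\eps$ on $D$, and then $\Lambda>1$ large. We then have $v<f$ on $\partial D$ and $v>f$ at $p$.

Extend $v$ to nearby parameters by the same formula. Subtract a function of $t$ that is zero near the given parameter and large near the boundary of the parameter range. By compactness, finitely many such functions $v_1,\dots,v_r$ have the property that at every point of $Z$ some $v_i$ exceeds $f$. Choose cutoff functions $\phi_i$, supported in the domain of $v_i$ and equal to $1$ near $\{v_i\ge f\}$. Put
$$F_\lambda=\lambda^{-1}\log\Bigl(e^{\lambda f}+\sum_i\phi_ie^{\lambda v_i}\Bigr).$$
\end{Construction}

\begin{lemma}\label{l:max}
For large $\lambda$, at every critical point of $F_\lambda$ in $\bigcup_i\operatorname{supp}\phi_i$ the Hessian is negative definite on $E_-$ and has at least $q+1$ positive eigenvalues.
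\end{lemma}

\begin{proof}
Suppose not. Take offending points $w_\lambda\to w$ along a sequence $\lambda\to\infty$. Write $v_0=f$, and let $J$ be the set of indices for which $v_i(w)$ is maximal. The remaining terms are exponentially small in $C^2$ near $w$, and $\phi_i=1$ near $w$ for $i\in J\setminus\{0\}$. Up to exponentially small errors, at $w_\lambda$ we have
\begin{equation}\label{e:soft}
0=\sum_{i\in J}\pi_i\,dv_i,\qquad \Hess F_\lambda=\sum_{i\in J}\pi_i\Hess v_i+\lambda\sum_{i\in J}\pi_i\,(dv_i)^2,
\end{equation}
where $\pi_i\ge0$ and $\sum\pi_i=1$. Every $v_i$ is a function of $x$, plus a negative multiple of $|y_-|^2$, plus a positive multiple of $|y_+|^2$. The first equation therefore shows that $y_\pm(w_\lambda)$ are exponentially small. The second then shows that the Hessian is negative definite on $E_-$.

Pass to a subsequence. Suppose first that $\lambda\pi_i\to\infty$ for some $i\neq0$. At $w$ the form $dv_i$ vanishes on $E_+$, but not on some vector $e$ in the $x$-directions. The first sum in the Hessian is bounded and uniformly positive on $E_+$. Hence the Hessian is positive definite on $\R e\oplus E_+$ for large $\lambda$.

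Otherwise $\lambda\pi_i$ is bounded for all $i\ne0$. Then $\pi_0\to1$, so $0\in J$ and $df(w)=0$. Since $0\in J$, we have $w\notin Z$. Thus $\Hess f$ has at least $q+1$ positive eigenvalues at $w$, and $\Hess F_\lambda\ge\Hess f-o(1)$. Either way we have a contradiction.
\end{proof}

Outside the supports of the $\phi_i$ nothing has changed, and these supports contain $Z$. So all critical points of $F_\lambda$ have at least $q+1$ positive eigenvalues. Those in the supports also have at least $a$ negative ones, which preserves (II).

Since $X_\xi$ is contractible, we may alter $Q$ away from $\Sigma(f)$ so that it takes values in $X_{E_-}$ on the supports. We put the critical points in the supports in $\Sigma_+$, with $\xi=E_-$, and remove them from $\Sigma_0$. By Remark \ref{r:formal}, $F_\lambda$ is a marked family equivalent to $f$. This proves Theorem \ref{t:trade}, assuming Proposition \ref{p:channels}.

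\section{Probes and Channels of Small Dimension}\label{s:low}

\subsection{Making local choices}
The next lemma is an elementary relative of \cite[Theorem 6.2]{GRW}. An \emph{object} will be a smooth family of some kind over a compact subset of $T$, its domain. Objects may be restricted to smaller domains. There will be a symmetric notion of two objects being \emph{compatible} at a parameter.

\begin{lemma}\label{l:select}
Let $A_1,\dots,A_r\subset\Int T$ be compact. Suppose that, given finitely many objects and a point $t\in A_i$, there is an object of type $i$, defined near $t$, that is compatible with each of them wherever both are defined. Then there is a finite set of pairwise compatible objects such that, for each $i$, the interiors of the domains of those of type $i$ cover $A_i$.
\end{lemma}

\begin{proof}
Run through the pairs $(i,\nu)$ with $0\le\nu\le k$. For each, cover $A_i$ by the interiors of the domains of finitely many objects of type $i$, compatible with all objects chosen for earlier pairs. Triangulate $T$ so finely that each star meeting $A_i$ lies in a member of each of the $k+1$ covers of $A_i$. In the barycentric subdivision, the open stars of the barycenters of the $\nu$-simplices are disjoint from one another. Shrink the cover of $T$ by all these stars to a cover by interiors of compact sets. To each such set that meets $A_i$, assign the restriction of an object chosen at stage $(i,\nu)$.
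\end{proof}

In our applications the conditions are open and the domains are closed. It will thus suffice to construct the new object at the single parameter $t$.

\subsection{Probes}
\begin{defn}
A \emph{probe} of height $c$ for $f_t$ is an immersion $\psi:[0,2]\times D^q\to\Int W$, missing the critical points, such that:
\begin{enumerate}
\item[(P1)] on $[0,1]\times D^q$, called the \emph{strip}, $\psi$ is the embedding of the disks $|y_+|^2\le20\eps$ over an embedded arc $\omega\subset(\Int N_0)_t$. The arc starts in $\Int B_0$ and is not tangent to $B$ there. Along it $f_t$ has negative derivative and $|f_t-c|<\eps$;
\item[(P2)] $f_t>c+10\eps$ on the \emph{outer boundary} $([0,2]\times\partial D^q)\cup(\{2\}\times D^q)$;
\item[(P3)] $\psi^{-1}(R)=\{0\}\times D^q$.
\end{enumerate}
We write $\sigma$ for the first coordinate. Serving is defined as for channels, using the point $\omega(0)$.
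\end{defn}

Probes extend to nearby parameters. By an arbitrarily small change near $\sigma=0$, one can make the strip first run a short distance in $B_t$, along an arc $\beta$ as in (C3) and Lemma \ref{l:normal}, before leaving $B_t$. We call this \emph{rounding}.

\begin{lemma}\label{l:probe}
Every $(t,p)\in Z$ is served by a probe. Its strip may be prescribed to lie over any sufficiently short arc near $p$ as in (P1).
\end{lemma}

\begin{proof}
Let $c=f_t(p)$. Choose a regular value $c'\in(c+15\eps,c+19\eps)$ and put $W'=\{f_t\ge c'\}$. A nearby Morse function has all indices at most $d-q$, so $(W',M_1)$ is $(q-1)$-connected. The pair $(W,M_1)$ is $q$-connected. Hence $(W,W')$ is $q$-connected.

The disk over $\omega(1)$ has its boundary in $W'$, so it can be compressed into $W'$. This gives a map of $[1,2]\times D^q$ satisfying (P2). Since $\{1\}\times D^q$ is a deformation retract, the Smale--Hirsch theorem approximates this map by an immersion extending the strip.

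We have $(q+1)+\dim B_t=d+1-a<d$. So we may perturb the immersion on $[1,2]\times D^q$ to miss $B_0$, as well as the critical points. Finally, apply to this part an isotopy which expands $y_+$ in a small neighborhood of $R$, until it misses $R$. This isotopy can only increase $f_t$.
\end{proof}

\subsection{Lowering a disk}
\begin{lemma}\label{l:lower}
Assume (II). Let $\Delta\subset\Int W$ be a compact submanifold of codimension $n$ missing the critical points of $f_t$. Let $Y$ be a finite union of compact immersed manifolds of codimension $n$. Let $\Gamma\subset\Delta\setminus(Y\cup R)$ be a compact set covered by countably many manifolds of dimension at most $3$, and let $\ell\in\R$.

Then $\Gamma$ has a neighborhood $U$ in $\Delta$ with the following property. For every smooth function $\ell\le h_1\le f_t|_\Delta$ equal to $f_t$ outside $U$, there is an embedding $\iota:\Delta\to W$ with $f_t\circ\iota=h_1$. It is the inclusion outside $U$, and $\iota(U)$ misses $Y$, $R$ and the critical points.
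\end{lemma}

\begin{proof}
Near each critical point split off at least four negative directions $y_-$, using the chart for those in $R$. Choose a gradient-like field which near these points contracts $y_-$ linearly, and which is tangent to $\{y_-=0\}$ near $R$. Choose compact pieces of the manifolds $\{y_-=0\}$, with smooth boundary and disjoint from $\Gamma$, containing $R_t$ and the critical points in their interiors.

A downward trajectory from $\Gamma$ which meets $R$, or converges to a critical point, has to cross the boundary of one of these pieces. These boundaries have codimension at least $5$, as do $Y$ and $\Delta$. The trajectories from $\Gamma$ sweep out a set of dimension at most $4$. By parametric transversality, after perturbing the field near $\Gamma$, no such trajectory meets these boundaries or $Y$, or returns to $\Delta$. We may also assume that the field is nowhere tangent to $\Delta$ along $\Gamma$.

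These trajectories then descend to level $\ell$. By compactness, the same statements hold down to that level for a neighborhood $U$ of $\Gamma$. Define $\iota(u)$ by flowing $u$ down to the level $h_1(u)$.
\end{proof}

\subsection{Proposition \ref{p:channels} in case (I), and in case (II) for $q\le2$}
Here $2(q+1)<d$. Suppose given $t$ and finitely many disks of dimension $q+1$ that meet $R$ only over arcs in $B_t$. For each $p\in Z_t$ in turn, choose a probe serving $p$ which is embedded and misses all previous disks. This is possible by general position. For the strip, start $\omega$ off the previous arcs, and note that the previous disks project to sets of dimension at most $4$ in $N_t$, which has dimension at least $6$.

Let $\Delta$ be such a probe, rounded, and put $h_0=f_t|_\Delta$. We may assume that $h_0$ has finitely many critical points. Choose a function $H\le h_0$ on $[0,2]\times D^q$ such that:
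\begin{itemize}
\item on each disk $\{\sigma\}\times D^q$ it is radial and strictly increasing, with a non-degenerate minimum;
\item it equals $h_0$ for $\sigma\le\frac12$, and exceeds $c+9\eps$ on the outer boundary.
\end{itemize}
To obtain $H$, take it very negative except near the outer boundary and near $\sigma\le\frac12$, and use (P1) and (P2). Interpolate from $H$ to $h_0$ in a thin collar of the outer boundary, keeping the values there above $c+9\eps$. This gives $h_1\le h_0$. The part of $\{h_1\le c+9\eps\}$ preceding a suitable value of $\sigma$ has the form required of the core of a channel, with $h_1$ in place of $f_t$.

In case (II), apply Lemma \ref{l:lower} with $\Gamma$ the support of $h_0-h_1$ and $Y$ the union of the previous disks. By Lemma \ref{l:normal} we obtain a channel for $f_t$ whose core is disjoint from them. Lemma \ref{l:select} then gives a system of channels.

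In case (I), use Lemma \ref{l:select} to select disjoint families of the disks $\Delta$ themselves. Equip them with coordinates $f=h_0(u)+z_1$ and with the functions $e=h_0-h_1\ge0$. Take the tubes $\Delta\times D^n_\delta$ so thin that they are disjoint, and miss $R$ over the support of $e$. In each tube replace $f$ by
$$h_0(u)+z_1-\tau(t)\,\mu(|z|)\,e(u).$$
Here $\mu$ is non-increasing, equal to $1$ near $0$ and to $0$ near $\delta$. The cutoff $\tau$ is supported in the interior of the domain of the disk, and we choose the cutoffs so that each point of $Z$ is served by a disk with $\tau=1$ near its parameter. Where $\tau=1$, the new function is $h_1+z_1$ near $z=0$. We thus have a system of channels.

At a new critical point, the vanishing of the $z$-derivative forces $z$ onto the negative $z_1$-axis, with $-\tau e\mu'=1$. The Hessian in the variables $z_2,\dots,z_n$ is therefore $|z|^{-1}$ times the identity. Now $n-1\ge d-5\ge\max(d-b,q+1)$. So the new points have at least $q+1$ positive eigenvalues. We put them in $\Sigma_-$, with $\eta$ spanned by $d-b$ of these variables. The tubes contained no critical points before, so we may take $Q\in X^\eta$ throughout them. By Remark \ref{r:formal} the new marked family is equivalent to the old one. \qed

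\section{Straightening Probes}\label{s:straight}

From now on we assume (II) and $q\ge3$. A \emph{system of probes} is a finite set of families of probes over compact subsets of $\Int T$, such that each point of $Z$ is served by one defined near its parameter. Such systems exist by Lemma \ref{l:probe} and compactness.

\begin{defn}
Let $\ell:T\to\R$ be smooth. A system is \emph{straight up to} $\ell$ if the following hold for each $t$, on the preimage of $\{f_t\le\ell(t)\}$:
\begin{enumerate}
\item[(i)] the disjoint union of the probes defined at $t$ is injective;
\item[(ii)] at every critical point of $f_t\circ\psi$, the Hessian has at least $q$ positive eigenvalues.
\end{enumerate}
\end{defn}

\begin{proposition}\label{p:straight}
There is a system of probes that is straight up to a constant exceeding $c+10\eps$, for all of its heights $c$.
\end{proposition}

A probe can be pushed off itself along a normal field. On the strip we use a normal field of $\omega$ in $N_t$ which is tangent to $B_t$ at $\omega(0)$. By a \emph{copy} of a probe we mean a small push-off, followed by a much smaller perturbation through probes. If a system is straight up to $\ell$, then in $\{f\le\ell\}$ a sufficiently close copy is embedded, satisfies (ii), and misses all probes of the system. It also misses any given compact set that is disjoint from the original probe there.

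Write the compact set $Z$ as a union of compact sets $Z_i$, with $Z_i$ served by the $i$-th probe. Close copies of that probe still serve $Z_i$. When applying Lemma \ref{l:select} to copies, we take $A_i$ to be the projection of $Z_i$.

\subsection{Windows}
Let $t_0$ be a parameter and $c_0<0$. Choose a compact codimension zero submanifold of $N_{t_0}$ containing $(N_0)_{t_0}$ in its interior. Take its boundary free of critical points of $f_{t_0}$ and transverse to the level $c_0$. For each critical point at level $c_0$ outside it, split off $q$ positive directions and take a small $(n+1)$-ball in the complementary directions, again with boundary transverse to that level. Let $P$ be the disjoint union of these manifolds.

This construction extends over a neighborhood $V\times J$ of $(t_0,c_0)$, called a \emph{window}, with the following properties.
\begin{enumerate}
\item[(W1)] A slight extension of $P_t$ has a tubular neighborhood in which $f_t=f_t|_{\{y=0\}}+|y|^2$, where $y\in\R^q$. Near $N_0$ we have $y=y_+$.
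\item[(W2)] $\Int P_t$ contains $(N_0)_t$ and all critical points with values in $J$. The levels in $J$ are transverse to $\partial P_t$.
\end{enumerate}
Choose a smooth function $\rho\ge0$ on $V\times W$ with zero set $P$. Near $P$ let it be $|y|^2+\rho_0$, where $\rho_0$ is a function of a collar coordinate of $\partial P$ that vanishes on $P$. On the disks $|y_+|^2\le25\eps$ over a neighborhood of $N_0$, let it be $|y_+|^2$.

Near each regular point of $f$ in $f^{-1}(J)$ there is a vector field $\zeta$ with
\begin{equation}\label{e:field}
\zeta f=1,\qquad|\zeta\rho|\le C\rho
\end{equation}
for some $C$. This is clear where $\rho>0$. Along $P$, by (W2), we can take $\zeta$ to preserve both $y$ and $\rho_0$.

Using compactness, a fine partition of unity on $T$, and small increments, we find smooth functions $\ell_0\le\ell_1\le\dots\le\ell_r$ with the following properties. The first is a constant below all probes of a given system. The last is a negative constant as in Proposition \ref{p:straight}. For each $i$ there is a window such that $\ell_{i+1}-\ell_i$ has compact support in $V$, and both functions map $V$ into a compact subinterval of $\Int J$. It therefore suffices to prove the following lemma.

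\begin{lemma}
If there is a system straight up to $\ell=\ell_i$, then there is one, with the same heights, straight up to $\ell'=\ell_{i+1}$.
\end{lemma}

\begin{proof}
Let $A\subset V$ be the support of $\ell'-\ell$.

\emph{Step 1: general position.} We replace the system by a system of copies, still straight up to $\ell$, such that for $t\in A$:
\begin{enumerate}
\item[(G1)] $\ell(t)$ is a regular value of each $f_t\circ\psi$;
\item[(G2)] each $\psi$ is transverse to $\{y=0\}$ along $P_t$, and the resulting curves are transverse to the level $\ell(t)$ and do not meet $\partial P_t$ at that level;
\item[(G3)] the disjoint union of the probes is injective on the preimage of $P_t$.
\end{enumerate}
We use Lemma \ref{l:select}, taking as objects the copies which in $\{f\le\ell\}$ are disjoint from the original probes. Given finitely many of these and a parameter $t$, a closer copy misses them all in $\{f_t\le\ell(t)\}$.

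Conditions (G1) and (G2) are automatic on the strip and generic elsewhere, since $\partial P_t\cap\{f_t=\ell(t)\}$ has dimension $n-1$. Condition (G3) is generic too. The earlier copies meet $P_t$ in curves, which a probe of codimension $n$ avoids, and a probe's own curves are generically embedded in the $(n+1)$-manifold $P_t$. On the strip one achieves this by perturbing $\omega$.

\emph{Step 2: steepening the function.} Put $\chi(s)=e^{Cs-1/s}$ for $s>0$ and $\chi(s)=0$ otherwise, where $C$ will be fixed in Step 3. Let
$$f^\lambda=f+\lambda\,\chi(f-\ell)\,\rho.$$
We claim that for large $\lambda$ and all $t\in A$, conditions (i) and (ii) hold for $f^\lambda$ in place of $f$, on the preimage of $\{f^\lambda\le\ell'\}$.

As $\lambda\to\infty$, this set shrinks into any given neighborhood of $\{f\le\ell\}\cup P$. The probes are immersions, and they are jointly injective over $\{f\le\ell\}\cup P$. By compactness they are jointly injective over a neighborhood. This proves (i).

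For (ii) there are three regions. Where $f\le\ell$, the functions $f^\lambda$ and $f$ agree to infinite order.

Near a point of a probe at level $\ell$, there is a field $\zeta$ tangent to the probe with $\zeta f=1$ and $|\zeta\rho|\le C_1\rho$. Off $P$ this follows from (G1). On $P$, (G2) says that $(y,f)$ are local coordinates on the probe, and that $\rho=|y|^2$ nearby. Then
$$\zeta f^\lambda\ge1+\lambda\rho\,(\chi'-C_1\chi).$$
Since $\chi'/\chi\to\infty$ at $0$, there is a $\delta>0$, independent of $\lambda$, such that $f^\lambda\circ\psi$ has no critical points where $\ell<f\le\ell+\delta$.

Finally, where $f\ge\ell+\delta$ and $f^\lambda\le\ell'$, we have $\rho=O(\lambda^{-1})$. These points therefore approach $P$. In fixed local coordinates on the probe,
$$\lambda^{-1}\Hess(f^\lambda\circ\psi)=\chi(f-\ell)\Hess(\rho\circ\psi)+o(1).$$
The function $\rho_0$ is flat along $P$. So in the limit $\Hess(\rho\circ\psi)$ is $2|dy|^2$, which has rank $q$ by (G2). This proves the claim.

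\emph{Step 3: moving the probes instead.} We solve the linear equation $df^\lambda(Y_\lambda)=\chi\rho$ for a vector field $Y_\lambda$ on $f^{-1}(J)$. On the open set over $\Int P$ where $\rho=|y|^2$, take
$$Y_\lambda=\frac{\chi\; y\cdot\partial_y}{2(1+\lambda\chi+\lambda\chi'|y|^2)}.$$
We use only this solution near the critical points and near the disks $|y_+|^2\le20\eps$ over $N_0$. After shrinking the window slightly, the remaining region is covered by finitely many fields as in (\ref{e:field}), with a common constant $C$. Since $\chi'\ge C\chi$, they satisfy $\zeta f^\lambda\ge1$, and we take $Y_\lambda=\chi\rho\,\zeta/\zeta f^\lambda$. Combine these solutions by a partition of unity. The result satisfies $Y_\lambda f\ge0$, and vanishes on $\{f\le\ell\}$ and at the critical points.

Let $\theta$ be a cutoff on $\R$, equal to $1$ up to $\sup_V\ell'$ and to $0$ near and beyond the top of $J$. Let $\Psi_\lambda$ be the flow of the time-dependent field $-\theta(f^\lambda)Y_\lambda$. Then
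$$\tfrac{d}{d\lambda}\,f^\lambda\circ\Psi_\lambda=\bigl((1-\theta(f^\lambda))\chi\rho\bigr)\circ\Psi_\lambda.$$
Hence $\Psi_\lambda$ carries $\{f\le\ell'\}$ onto $\{f^\lambda\le\ell'\}$, and $f^\lambda\circ\Psi_\lambda=f$ there.

Let $\lambda=\lambda(t)$ have compact support in $V$ and be a large constant on $A$. Replace each probe $\psi$ by $\Psi_{\lambda}^{-1}\circ\psi$. Step 2 gives straightness up to $\ell'$ over $A$. Off $A$ we have $\ell'=\ell$, and nothing has moved in $\{f\le\ell\}$.

The diffeomorphism $\Psi_\lambda^{-1}$ does not decrease $f$, and it fixes the critical points. Over $N_0$ it moves points radially outward in the disks $|y_+|^2\le20\eps$. Thus (P2) and (P3) persist, apart from the portion of the strip that has left these disks. That portion lies above $c+10\eps$, and we trim it off to restore (P1).
\end{proof}

This completes the proof of Proposition \ref{p:straight}.

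\section{Channels of Large Dimension}\label{s:high}

We now finish the proof of Proposition \ref{p:channels}, under the assumptions (II) and $q\ge3$. Fix a system of probes as in Proposition \ref{p:straight}. We apply Lemma \ref{l:select} to channels whose cores miss all of these probes.

Fix $t$, a probe of height $c$, and finitely many such channels. Let $Y$ be the union of their cores and of all the probes at $t$. We must build a channel of height $c$, starting close to the start of the given probe, whose core misses $Y$.

\emph{Step 1: a one-handlebody.} Take a close copy $\psi$ of the probe on which $f_t$ is Morse. Below $c+10\eps$ it is embedded, misses $Y$, and has only critical points of index $0$ and $1$. Choose $h\in(c+9\eps,c+10\eps)$ to be a regular value of $f_t$ and of its restrictions to $\psi$ and to the manifolds making up $Y$ and $R_t$.

Let $\Delta_1$ be the component of $\{\sigma\ge1,\ f_t\circ\psi\le h\}$ that meets the strip. Its boundary consists of a $q$-disk in $\{\sigma=1\}$ and a part in the level set $L=\{f_t=h\}$. Since $f_t$ decreases along $\omega$, it increases outward along the entire boundary. The manifold $\Delta_1$ is orientable, so it is a boundary connected sum of copies of $S^1\times D^q$. Choose disjoint circles in $\partial\Delta_1\cap L$, one running once over each $1$-handle.

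\emph{Step 2: a disk.} These circles lie in the probe, which is a disk, so they are null-homotopic in $W$. All critical points of $f_t$ have at least three positive and three negative eigenvalues. Hence $L\to W$ is $2$-connected, and the circles bound $2$-disks in $L$. By general position these are embedded and disjoint. They miss $Y$ and $R$, and meet the copy only along their boundaries.

The normal bundle of each circle in $\partial\Delta_1$ is oriented of rank $q-1$. It extends to a subbundle of the normal bundle of the $2$-disk in $L$, because the oriented Grassmannian of $(q-1)$-planes in $\R^{d-3}$ is simply connected. Perform ambient surgery on thin thickenings of the $2$-disks, in a collar $L\times[h,h']$ with $h'$ close to $h$. This enlarges $\Delta_1$ to an embedded manifold $\Delta_2$, still missing $Y$ and $R$.

Each new $2$-handle cancels a $1$-handle, so $\Delta_2$ is a standard disk with corners. On it $f_t$ is Morse with indices at most $2$, and increases outward along the boundary. Apart from the face $\sigma=1$, the boundary lies at level $h'$. Attach the part of the strip below $h'$ along that face.

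\emph{Step 3: a single critical point.} Let $\Gamma\subset\Int\Delta_2$ be the union of the descending manifolds for a gradient-like field of $f_t|_{\Delta_2}$ that points outward on the boundary. It is compact and has dimension at most $2$. Apply Lemma \ref{l:lower} to $\Delta_2$ with its strip attached, taking $\ell=\min_{\Delta_2}f_t-2$. This gives a neighborhood $U\subset\Int\Delta_2$ of $\Gamma$.

Round the corners of $\Delta_2$ and flow it downward within itself. After a long time it becomes a smooth disk $U'\subset U$ whose boundary is transverse to the field. Choose $h_1$ on $U'$ with values in $[\ell,\ell+1]$, with a single non-degenerate minimum as its only critical point, and with $\partial U'$ as a regular level. Extend it so that it increases along the field, is at most $f_t$, and equals $f_t$ outside $U$.

Lemma \ref{l:lower} now re-embeds our manifold, away from $Y$ and with the strip unchanged. Call the image $\Delta_3$. It meets $R$ only along its initial face. On it $f_t$ has exactly one critical point, a non-degenerate minimum.

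\emph{Step 4: coordinates.} Extend the decreasing function $f_t\circ\omega$ on $[0,1]$ to a function $\gamma$ on $[0,2]$ with $\gamma(2)=h'$. Let its only critical point be a non-degenerate minimum, with the same value as the minimum on $\Delta_3$. We claim that the coordinates of the strip extend to a diffeomorphism
$$\Delta_3\cong\{\gamma(\sigma)+|y_+|^2\le h'\}$$
carrying $f_t$ to $\gamma(\sigma)+|y_+|^2$.

To see this, cap off both sides along $\sigma=0$, by continuing $\gamma$ monotonically to negative $\sigma$ until it reaches $h'$. Both become disks carrying a function with a single minimum and constant boundary values. The Morse lemma and the gradient flows identify them, preserving the functions. We now have two level-preserving embeddings of the union of the cap and the strip, and this union meets each level sphere in at most one $q$-disk. After composing with a reflection if necessary, the disk theorem makes the two embeddings isotopic through level-preserving embeddings. Isotopy extension proves the claim.

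Restrict to $\{f_t\le c+9\eps\}$, stop at the first $\sigma$ where $\gamma$ reaches $c+8\eps$, and round the strip. By Lemma \ref{l:normal} the result is the core of a channel. It misses $Y$, and it serves the required points of $Z$. Lemma \ref{l:select} now provides a system of channels. This proves Proposition \ref{p:channels}, and with it Theorem \ref{t:trade} and Theorem A. \qed

\begin{thebibliography}{EM02}
\bibitem[EM97]{EM97} Y. Eliashberg and N. Mishachev, \emph{Wrinkling of smooth mappings and its applications I}, Invent. Math. 130 (1997).
\bibitem[EM00]{EM00} Y. Eliashberg and N. Mishachev, \emph{Wrinkling of smooth mappings II: wrinkling of embeddings and K. Igusa's theorem}, Topology 39 (2000).
\bibitem[EM02]{EM02} Y. Eliashberg and N. Mishachev, \emph{Introduction to the h-principle}, Grad. Stud. Math. 48, AMS, 2002.
\bibitem[EM12]{EM12} Y. Eliashberg and N. Mishachev, \emph{The space of framed functions is contractible}, arXiv:1108.1000.
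\bibitem[F]{F} G. Frenck, \emph{The action of the mapping class group on metrics of positive scalar curvature}, arXiv:1912.08613.
\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).
\bibitem[H]{H} A. Hatcher, \emph{Higher simple homotopy theory}, Ann. of Math. 102 (1975).
\bibitem[I84]{I84} K. Igusa, \emph{Higher singularities of smooth functions are unnecessary}, Ann. of Math. 119 (1984).
\bibitem[I88]{I88} K. Igusa, \emph{The stability theorem for smooth pseudoisotopies}, K-Theory 2 (1988).
\bibitem[K]{K} A. Kupers, \emph{Three applications of delooping to h-principles}, arXiv:1701.06788.
\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).
\bibitem[P]{P} N. Perlmutter, \emph{Cobordism categories and parametrized Morse theory}, arXiv:1703.01047.
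\bibitem[T]{T} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\bibitem[V]{V} V. Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}, AMS, 1994.
\bibitem[W]{W} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).
\bibitem[Wa]{Wa} M. Walsh, \emph{Metrics of positive scalar curvature and generalised Morse functions, part II}, arXiv:0910.2114.
\bibitem[Wr]{Wr} D. Wrazidlo, \emph{Bordism of constrained Morse functions}, arXiv:1803.11177.
\end{thebibliography}

\end{document}
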